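\documentclass[10pt, leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{fullpage}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Sw}{\mathrm{Sw}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}

\begin{document}
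\title{Reconstruction of affine varieties from Artin-Schreier-Witt characters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a smooth affine variety of any dimension over a finite field is determined, up to perfection, by its group of Artin-Schreier-Witt characters together with their $L$-functions. More precisely, every isomorphism of these groups which preserves $L$-functions is geometric. We deduce the isomorphism form of Grothendieck's anabelian conjecture for all smooth affine varieties over finite fields, which Tamagawa proved for curves.
\end{abstract}

\tableofcontents

\section{Introduction: characters with modulus}

An $\Af^1$-invariant cohomology theory cannot distinguish $X$ from $X\times\Af^1$. The theory of modulus pairs \cite{KMSY21} keeps some of the information which is lost in this way, and the Witt and Hodge-Witt sheaves with modulus of Koizumi \cite{K23} and Shiho \cite{Sh24} are its basic examples in characteristic $p$. In this article we ask how much of $X$ such invariants retain. For smooth affine varieties over finite fields, we show that the characters defined by Witt vectors retain the whole variety.

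We begin with the definitions. We fix a prime $p$. Schemes, morphisms and degrees of closed points are taken over $\F_p$ unless we say otherwise. A \emph{smooth affine variety} is a connected smooth affine $\F_p$-scheme of positive dimension, so its field of constants may be any finite field of characteristic $p$. We write $|X|$ for the set of closed points of $X$, $Z_0(X)$ for the free abelian group on $|X|$, $\Fr$ for the absolute Frobenius and $X_{\perf}$ for the perfection.

For an affine scheme $X=\Spec A$ of finite type, put
\[
H_n(X):=W_n(A)/(F-1)W_n(A)=H^1_{\rm et}(X,\Z/p^n),\qquad
H(X):=\varinjlim_n H_n(X)=H^1_{\rm et}(X,\Q_p/\Z_p).
\]
The elements of $H(X)$ are the Artin-Schreier-Witt characters of $X$, which we simply call characters. The character $\chi=[f]$ defined by $f\in W_n(A)$ has at $x\in|X|$ the value
\[
\chi(x):=p^{-n}\,\Tr_{W_n(k(x))/W_n(\F_p)}f(x)\in\Q_p/\Z_p\subseteq\Q/\Z,
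\]
and its $L$-function is
\[
L(X,\chi):=\prod_{x\in|X|}\bigl(1-\exp(2\pi\sqrt{-1}\,\chi(x))\,T^{\deg x}\bigr)^{-1}.
\]

A modulus bounds the ramification of a character. Let $K$ be a henselian discrete valuation field of characteristic $p$ with uniformizer $t$. The filtration which defines the Witt sheaf with modulus in \cite{K23}, \cite{Sh24} is given at positive integers by
\[
{\rm Fil}_{r+1}W_n(K)=\{f\mid \underline{t}^{\,r}F^{n-1}(f)\in W_n(\cO_K)\}\qquad(r\geq0).
\]
It goes back to Brylinski \cite{B83} and Kato \cite{K89}. The Swan conductor of a character is the least $r$ for which the character has a representative in ${\rm Fil}_{r+1}$. For the relation of characters with bounded ramification to Chow groups with modulus, see Kerz-Saito \cite{KS16}, and for their relation to de Rham-Witt complexes, see Krishna-Majumder \cite{KM26}.

In dimension one there are several reconstruction theorems. The following is the closest to ours.

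\begin{thm}[Cornelissen-de Smit-Li-Marcolli-Smit \cite{CSLMS19}]\label{thm:global}
Two global fields are isomorphic if there is an isomorphism between the character groups of their absolute Galois groups which preserves $L$-functions.
\end{thm}

This theorem uses characters of all orders, ramified at arbitrary places. Bogomolov-Korotiaev-Tschinkel \cite{BKT10}, Zilber \cite{Z14} and Booher-Voloch \cite{BV21} study the reconstruction of a curve from abelian data over all extensions of the constant field. For the full fundamental group, the following is known.

\begin{thm}[Tamagawa \cite{T97}]\label{thm:tamagawa}
Every isomorphism between the etale fundamental groups of two smooth affine curves over finite fields is induced by an isomorphism of the curves.
\end{thm}

In higher dimensions, anabelian theorems for fundamental groups of varieties have mostly concerned special varieties built from hyperbolic curves; see for example \cite{SS16}. Our main result needs no hypothesis of this kind. It uses only the characters of $p$-power order of the given variety, with no extension of constants.

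\begin{thm}\label{thm:main}
Let $X,Y$ be smooth affine varieties and let $\alpha:H(Y)\lra H(X)$ be an isomorphism of groups such that $L(X,\alpha\chi)=L(Y,\chi)$ for all $\chi\in H(Y)$. Then $\alpha=u^*$ for an isomorphism $u:X_{\perf}\lra Y_{\perf}$, which is unique up to a power of $\Fr$.
\end{thm}

Conversely, every isomorphism of perfections gives such an $\alpha$, and $\Fr$ gives the identity. So the theorem describes all the isomorphisms $\alpha$. We do not assume that $X$ and $Y$ have the same dimension, nor that $\alpha$ respects moduli.

The main idea of the proof is that $L$-functions detect the modulus. The conductor of a character along a curve in $X$ is bounded by the degrees of finitely many twists of its $L$-function. Applying this to monomials on $Y$, we find that $\alpha$ increases conductors along such curves at most linearly. An auxiliary polynomial then shows that curves in $X$ correspond to curves in $Y$. On a curve, we recover addition from the multiplicative data given by class field theory. This goal is that of Uchida \cite{U77}, but we have only the $p$-part of the data, at finitely many places. We use instead finite differences and Liouville's inequality, in the manner of transcendence theory. Finally we glue the curves in a family.

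For a connected scheme $X$, let $\deg:\pi_1(X)\lra{\rm Gal}(\Fb/\F_p)=\widehat{\Z}$ be the natural map. Combining Theorem \ref{thm:main} with Tamagawa's method for detecting Frobenius elements and a theorem of Achinger \cite{A17}, we obtain an analogue of Theorem \ref{thm:tamagawa} in every dimension.

\begin{cor}\label{cor:anab}
Let $X,Y$ be smooth affine varieties. Then the natural map
\[
{\rm Isom}(X_{\perf},Y_{\perf})/\Fr^{\Z}\lra
{\rm Isom}_{\deg}(\pi_1(X),\pi_1(Y))/{\rm Inn}(\pi_1(Y))
\]
is bijective, where ${\rm Isom}_{\deg}$ denotes the set of isomorphisms of profinite groups which commute with $\deg$.
\end{cor}

Section 2 contains the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:anab}. The Appendix proves the inequality of Euler characteristics from which we obtain the bound on conductors.

\section{Proofs}

We first collect standard facts. The group $H(X)$ is invariant under universal homeomorphisms, its $p$-torsion is $H_1(X)$, and restriction to a closed subscheme is surjective. By the Chebotarev density theorem, a character of a normal connected scheme is zero if it vanishes at the closed points of a dense open subset.

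We write $e(-)$ for the Euler characteristic with compact support over $\Fb$. The degree of a rational function in $T$ is the degree of its numerator minus that of its denominator. By the trace formula, $\deg L(X,\chi)=-e(X_{\Fb},\cL_\chi)$, where $\cL_\chi$ is the sheaf of rank one attached to $\chi$. Here $\cL_\chi$ may have $\ell$-adic coefficients or coefficients in a finite field of characteristic $\ell\neq p$.

Let $\Gamma$ be a smooth affine variety of dimension one. Put $\sw(\chi):=\sum_P\deg P\cdot\Sw_P(\chi)$, where $P$ runs through the points at infinity of $\Gamma$. The Grothendieck-Ogg-Shafarevich formula gives
\begin{equation}\label{eq:gos}
\deg L(\Gamma,\chi)=\deg L(\Gamma,0)+\sw(\chi).
\end{equation}
By Weil's theorem, the zeros of $L(\Gamma,\chi)$ have absolute value $1$ or $p^{-1/2}$ and its poles have absolute value $p^{-1}$. There are no poles if $\chi$ is geometrically nontrivial, and no zeros of absolute value $1$ if $\chi$ is ramified at every point at infinity.

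We extend each character additively to zero-cycles.

\begin{lem}\label{lem:interp}
Let $X$ be an affine scheme of finite type, $Z\subseteq X$ a closed subset and $x_1,\dots,x_r$ distinct closed points outside $Z$. Then there is a character which vanishes on $|Z|$ and takes any prescribed values at $x_1,\dots,x_r$. If these values are killed by $p$, it can be taken to be $[f]$ for a function $f$ vanishing on $Z$. In particular, a zero-cycle killed by all characters is zero.
\end{lem}

\begin{proof}
This follows from the Chinese remainder theorem and the surjectivity of the trace $W_n(k(x_i))\lra W_n(\F_p)$.
\end{proof}

The next lemma is known (cf.\ \cite{St02}). It will give the uniqueness in Theorem \ref{thm:main}.

\begin{lem}\label{lem:unique}
Let $u,u':W\lra Y$ be morphisms of affine schemes of finite type, with $W$ integral of dimension $d\geq1$. If they induce the same map $|W|\lra|Y|$, then $\Fr^a\circ u=\Fr^b\circ u'$ for some $a,b\geq0$.
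\end{lem}

\begin{proof}
Every point of $W(\F_{p^n})$ satisfies one of the equations $u=\Fr^j u'$, $u'=\Fr^j u$ with $0\leq j\leq n/2$. Suppose that no equation of this form holds identically. By B\'ezout's theorem, each of them has $O(p^{n/2}p^{n(d-1)})$ solutions, uniformly in $j$ and $n$. Thus $\#W(\F_{p^n})=O(np^{nd-n/2})$, which contradicts the Lang-Weil estimate.
\end{proof}

From now until the end of the proof of Theorem \ref{thm:main}, we fix $X=\Spec A$, $Y=\Spec B$ and $\alpha$ as in that theorem.

\begin{lem}\label{lem:phi}
There is a unique bijection $\varphi:|X|\lra|Y|$ such that $(\alpha\chi)(x)=\chi(\varphi(x))$ for all $\chi\in H(Y)$ and $x\in|X|$. It preserves degrees.
\end{lem}

\begin{proof}
The coefficient of $T^n$ in $L(Y,\chi)$ is the sum of $\exp(2\pi\sqrt{-1}\chi(z))$ over the effective zero-cycles $z$ of degree $n$. By Lemma \ref{lem:interp}, the summands are distinct homomorphisms $H(Y)\lra\mathbb{C}^\times$. The same holds for $L(X,\alpha\chi)$. Distinct homomorphisms are linearly independent, so the two sets of summands coincide. We obtain an additive bijection between the monoids of effective zero-cycles which preserves degrees. It restricts to the required bijection on indecomposable elements.
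\end{proof}

Put $d:=\dim X$ and choose a finite surjective morphism $(s_1,\dots,s_d):X\lra\Af^d$. The generic fibre of $(s_1,\dots,s_{d-1}):X\lra\Af^{d-1}$ is normal. It stays normal over a separable closure of the base field, so the normalization of the reduced geometric generic fibre is a universal homeomorphism. By spreading out, there is a dense open subset $S_0\subseteq\Af^{d-1}$ such that, for $t\in|S_0|$, the normalization of $(X_t)_{\rm red}$ is a universal homeomorphism. We call a connected component $\Gamma$ of such a normalization a \emph{good curve}. We regard $|\Gamma|$ as a subset of $|X|$. This does not change degrees, and $H(X)\lra H(\Gamma)$ is surjective.

Choose generators $g_1,\dots,g_N$ of the $\F_p$-algebra $B$, and let $B_D$ be the span of the monomials in them of degree at most $D$. For a good curve $\Gamma$ and $b\in B$, put $b_\Gamma:=(\alpha[b])|_\Gamma\in H_1(\Gamma)$.

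\begin{prop}\label{prop:linear}
For each good curve $\Gamma$ there is a constant $c$ such that, for all $D\geq1$, we have $\sw(b_\Gamma)\leq cD$ for $b\in B_D$, and the image of $B_D$ in $H_1(\Gamma)$ has dimension at most $cD$.
\end{prop}

\begin{proof}
Put $m:=p^2+1$, and let $C\lra\Af^1_{\Fb}$ be the etale covering $y^p-y=z^m$. The curve $C$ has genus $(p-1)p^2/2\geq2$. Let $W\lra X_{\Fb}$ be the pullback of $C^d\lra\Af^d_{\Fb}$. It is a $(\Z/p)^d$-covering whose characters are
\[
\eta_a:=[a_1s_1^m+\dots+a_ds_d^m]\in H_1(X)\qquad(a\in\F_p^d).
\]
Let $\Gamma$ lie over $t\in|S_0|$. Choose a geometric point $\bar t$ over $t$ and a point of $C^{d-1}$ over $\bar t$, and let $W_1$ be the fibre of $W\lra C^{d-1}$ at that point. It is an etale $\Z/p$-covering of $X_{\bar t}$.

Let $\chi\in H_1(X)$ and let $P$ be a point at infinity of $\Gamma$. We decompose both coverings into characters. The Grothendieck-Ogg-Shafarevich formula on the normalization of $X_{\bar t}$ and Proposition \ref{prop:euler} give
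\begin{equation}\label{eq:bound}
\Sw_P(\chi|_\Gamma)-p\,e(X_{\bar t})\leq-e(W_1,\cL_\chi)\leq(-1)^de(W,\cL_\chi)
\leq\sum_{a\in\F_p^d}|\deg L(X,\chi+\eta_a)|.
\end{equation}
Choose $h_a\in B$ with $\alpha[h_a]=\eta_a$. For $\chi=\alpha[b]$, the last sum is $\sum_a|\deg L(Y,[b+h_a])|$.

We claim that this sum is $O(D)$ when $b$ is a \emph{monomial} of degree at most $D$. We use the theorem of Adolphson-Sperber \cite{AS87}: for any Laurent polynomial $f$ in $n$ variables over a finite field,
\[
|\deg L(\mathbb{G}_m^n,[f])|\leq n!\,{\rm vol}\,\Delta(f),
\]
where $\Delta(f)\subseteq\mathbb{R}^n$ is the convex hull of the origin and the exponents of $f$. Let $f_1,\dots,f_r$ be equations of $Y$ in $\Af^N$, and lift $h_a$ to a polynomial. The exponential sums over $\F_{p^n}$ of
\[
b+h_a+w_1f_1+\dots+w_rf_r
\]
on $\Af^{N+r}$ are $p^{nr}$ times those of $b+h_a$ on $Y$. So the two $L$-functions have the same degree. Now stratify $\Af^{N+r}$ by coordinate tori. On each torus, the Newton polytope is contained in $\Delta_0+[0,1]v$, where $\Delta_0$ is a convex body independent of $b$ and $v$ is a vector of length at most $D$. This set has volume $O(D)$, which proves the claim.

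Thus $\Sw_P(b_\Gamma)=O(D)$ for monomials. The same bound holds on $B_D$ because $\Sw_P(\chi+\chi')\leq\max(\Sw_P\chi,\Sw_P\chi')$. Finally, an element of $H_1(\Gamma)$ with all Swan conductors at most $M$ is determined, up to the finite group of unramified characters, by polar parts of order at most $M$. This gives the bound on the dimension.
\end{proof}

For a set $\Sigma$ of closed points of a scheme, let $N_n(\Sigma)$ be the sum of $\deg x$ over the $x\in\Sigma$ whose degree divides $n$. This is the number of $\F_{p^n}$-valued points over $\Sigma$, and it is preserved by $\varphi$. We call a set $\Sigma$ of closed points of a curve \emph{thick} if $\limsup_n p^{-n}N_n(\Sigma)>0$.

\begin{lem}\label{lem:count}
Let $\Gamma$ be a smooth affine variety of dimension one. There is a constant $c_\Gamma$ with the following property. If $J\subseteq H_1(\Gamma)$ is a finite subgroup whose elements satisfy $\sw\leq M$ and vanish on $\Sigma\subseteq|\Gamma|$, then
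\[
N_n(\Sigma)\leq\frac{p}{\#J}N_n(|\Gamma|)+(c_\Gamma+M)p^{n/2}\qquad(n\geq1).
\]
In particular, only finitely many elements of $H_1(\Gamma)$ vanish on a given thick set.
\end{lem}

\begin{proof}
By orthogonality, $N_n(\Sigma)$ is at most the average over $\chi\in J$ of the exponential sum of $\chi$ on $\Gamma(\F_{p^n})$. At most $p$ elements of $J$ are geometrically trivial. For the others we use \eqref{eq:gos} and Weil's theorem. If $\Sigma$ is thick, letting $n$ grow gives a bound on $\#J$ which does not depend on $M$.
\end{proof}

Now we prove that $\varphi$ sends good curves to curves.

\begin{prop}\label{prop:curves}
Let $\Gamma$ be a good curve. Then $\varphi(|\Gamma|)=|E|$ for an integral closed curve $E\subseteq Y$. The normalization $\Gamma'\lra E$ is a universal homeomorphism, and $\alpha$ induces an isomorphism $H(\Gamma')\lra H(\Gamma)$ which preserves $L$-functions.
\end{prop}

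\begin{proof}
Put $\Sigma:=\varphi(|\Gamma|)$. We will use that $B_n$ surjects onto every quotient algebra of $B$ of dimension at most $n$. Indeed, the images of $B_0\subseteq B_1\subseteq\cdots$ increase strictly until they fill the quotient.

\smallskip\noindent
{\bf claim.} For any $i\neq j$, some nonzero polynomial in two variables, evaluated at $(g_i,g_j)$, vanishes at all but finitely many points of $\Sigma$.
\smallskip

Let $n$ be a large multiple of the degree of the constant field of $\Gamma$, so that $N_n(\Sigma)\geq p^n/2$. Put $D:=n^{N+1}$. The polynomials $f$ in two variables of degree at most $D$ form a space of dimension at least $D^2/2$. We also write $f$ for $f(g_i,g_j)$. By Proposition \ref{prop:linear}, the requirement
\[
(fb)_\Gamma=0\quad\text{for all }b\in B_n
\]
imposes at most $(n+1)^Nc(D+n)$ linear conditions. For large $n$ this is less than $D^2/2$, so there is a nonzero solution $f$. If $y\in\Sigma$ has degree at most $n$, then $B_n$ surjects onto $k(y)$. The trace form of $k(y)$ is nondegenerate, so $f(y)=0$. Hence some irreducible factor $f_0$ of $f$, with zero set $\Sigma_0$ in $\Sigma$, satisfies
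\begin{equation}\label{eq:Pn}
\deg f_0\leq n^{N+1},\qquad N_n(\Sigma_0)\geq n^{-N-1}N_n(\Sigma).
\end{equation}

We show that \eqref{eq:Pn} for $n$ implies \eqref{eq:Pn} for $2n$ with the same $f_0$, provided that $n$ exceeds a bound independent of $f_0$. Suppose that $\Sigma\setminus\Sigma_0$ contains $n$ points of degree at most $2n$. Then $f_0B_{2n^2}$ surjects onto the product of their residue fields. So its image $J$ in $H_1(\Gamma)$ has at least $p^n$ elements. These elements vanish on $\varphi^{-1}(\Sigma_0)$. Proposition \ref{prop:linear} and Lemma \ref{lem:count} give
\[
N_n(\Sigma_0)\leq p^{1-n}N_n(\Sigma)+\bigl(c_\Gamma+c(n^{N+1}+2n^2)\bigr)p^{n/2},
\]
which contradicts \eqref{eq:Pn} for large $n$. Therefore $N_{2n}(\Sigma\setminus\Sigma_0)\leq2n^2$, and \eqref{eq:Pn} holds for $2n$.

Repeating this step, we see that $\varphi^{-1}(\Sigma_0)$ is thick. By Lemma \ref{lem:count}, the ideal $f_0B$ has finite image in $H_1(\Gamma)$. This ideal surjects onto the product of the residue fields of any finite subset of $\Sigma\setminus\Sigma_0$. So $\Sigma\setminus\Sigma_0$ is finite, and the claim is proved.

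By the claim, the Zariski closure of $\Sigma$ has dimension one. Hence it contains an integral closed curve $E$ such that $\varphi^{-1}(\Sigma\cap E)$ is thick. Then $\Sigma\cap E$ is thick in $E$ too. Apply Lemma \ref{lem:count} on $\Gamma$ and on the normalization $\Gamma'$ of $E$, and apply Lemma \ref{lem:interp} to $E$ and to the image of $\Gamma$ in $X$. We find that $\Sigma\setminus|E|$ and $|E|\setminus\Sigma$ are finite.

Both sets are in fact empty. If $\chi\in H(Y)$ vanishes on $|E|$, then $\alpha\chi$ vanishes at almost all points of $\Gamma$, hence at all of them. So $\Sigma\subseteq|E|$ by Lemma \ref{lem:interp}. Similarly, if $\alpha\chi$ vanishes on $|\Gamma|$, then $\chi|_{\Gamma'}=0$. For $y\in|E|$ and $y'\in|\Gamma'|$ over $y$, this gives $[k(y'):k(y)]\chi(y)=0$. If $y$ were not in $\Sigma$, Lemma \ref{lem:interp} would allow $\chi(y)$ to be arbitrary. So $\Sigma=|E|$.

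Now we have
\[
L(\Gamma,\alpha\chi)=L(E,\chi)=L(\Gamma',\chi)\,Q_\chi(T),
\]
where $Q_\chi$ is a polynomial whose roots have absolute value $1$ and whose degree is $\sum_{y\in|E|}(\sum_{y'\mapsto y}\deg y'-\deg y)$. Choose $\chi$ so that $\alpha\chi$ is ramified at every point at infinity of $\Gamma$. Then the left hand side has no zero of absolute value $1$, and $L(\Gamma',\chi)$ has no pole of absolute value $1$. So $\deg Q_\chi=0$, which means that $\Gamma'\lra E$ is a universal homeomorphism. Thus $H(Y)\lra H(\Gamma')$ is surjective. Its kernel corresponds under $\alpha$ to the kernel of $H(X)\lra H(\Gamma)$, by the Chebotarev density theorem. This proves the last assertion.
\end{proof}

To treat curves, we need an estimate for the additive differences of a multiplicative map.

\begin{lem}\label{lem:diff}
Let $(K,v)$, $(K',v')$ be complete discrete valuation fields with maximal ideals $\mathfrak m$, $\mathfrak m'$. Let $\iota:1+\mathfrak m\lra1+\mathfrak m'$ be a homomorphism with $v'(\iota(u)-1)\geq v(u-1)$ for all $u$. Then, for $\epsilon_0,\dots,\epsilon_r\in\mathfrak m$,
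\[
v'\Bigl(\sum_{I\subseteq\{1,\dots,r\}}(-1)^{r-\#I}\,\iota\bigl(1+\epsilon_0+\textstyle\sum_{i\in I}\epsilon_i\bigr)\Bigr)\geq v(\epsilon_1)+\dots+v(\epsilon_r).
\]
\end{lem}

\begin{proof}
Put $u_I:=1+\epsilon_0+\sum_{i\in I}\epsilon_i$ and $w_J:=\prod_{I\subseteq J}u_I^{(-1)^{\#(J\setminus I)}}$, so that $u_I=\prod_{J\subseteq I}w_J$. As a power series over $\Z$ in the $\epsilon_i$, the element $w_J$ becomes $1$ when we put $\epsilon_i=0$ for one $i\in J$. So, for $J\neq\emptyset$, we have $\iota(w_J)=1+\delta_J$ with $v'(\delta_J)\geq\sum_{i\in J}v(\epsilon_i)$. Expand
\[
\iota(u_I)=\iota(w_\emptyset)\prod_{\emptyset\neq J\subseteq I}(1+\delta_J).
\]
A product of $\delta_J$'s survives in the alternating sum only if the sets $J$ in it cover $\{1,\dots,r\}$. This gives the estimate.
\end{proof}

\begin{prop}\label{prop:dimone}
Let $\Gamma,\Gamma'$ be smooth affine varieties of dimension one, and let $H(\Gamma')\lra H(\Gamma)$ be an isomorphism which preserves $L$-functions. Then the bijection $\varphi:|\Gamma|\lra|\Gamma'|$ given by Lemma \ref{lem:phi} is induced by an isomorphism $\Gamma\lra\Gamma'$.
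\end{prop}

\begin{proof}
We identify $H(\Gamma')$ with $H(\Gamma)$. Let $O,O'$ be the coordinate rings, $K,K'$ the function fields and $S,S'$ the sets of points at infinity. We write $\dv$ for the divisor on the complete curve and $\dv_\Gamma$ for its part on $\Gamma$. The proof has four steps.

\smallskip\noindent
(1) \emph{The points at infinity.}
By \eqref{eq:gos}, the function $\sw$ is the same for both curves. Call the set of points at which $\chi$ is ramified its support. We have $\sw(\chi+\eta)=\sw(\chi)+\sw(\eta)$ if and only if $\chi$ and $\eta$ have disjoint supports. By the Riemann-Roch theorem, for $P\in S$ and any large $m$ prime to $p$, there is a character with support $\{P\}$ and Swan conductor $m$. Hence the support of $\chi$ is contained in that of $\eta$ if and only if every character disjoint from $\eta$ is disjoint from $\chi$. The minimal nonempty supports therefore give a bijection $S\lra S'$, $P\mapsto P'$.

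If $\eta$ has support $\{P\}$ and $\sw(\eta)>\sw(\chi)$, then
\[
\deg P\cdot\Sw_P(\chi)=\sw(\chi)+\sw(\eta)-\sw(\chi+\eta)=\deg P'\cdot\Sw_{P'}(\chi).
\]
The values of $\Sw_P$ generate $\Z$, and so do those of $\Sw_{P'}$. Hence $\deg P=\deg P'$ and $\Sw_P=\Sw_{P'}$. We put $\varphi(P):=P'$ and extend $\varphi$ to divisors on the complete curves.

\smallskip\noindent
(2) \emph{Class field theory.}
Put $K_S:=\prod_{P\in S}K_P$ and $U:=\prod_{P\in S}U^1_P$, where $U^m_P=1+\mathfrak m_P^m$. Consider the class group $(Z_0(\Gamma)\times K_S^\times)/K^\times$. Its part of degree zero contains $U$ as a subgroup of finite index. So this part is the product of a pro-$p$ group and a finite group $G$ of order prime to $p$. By class field theory \cite{Se59}, \cite{Se62}, the reciprocity map from the class group to the dual of $H(\Gamma)$ extends the evaluation of characters on $Z_0(\Gamma)$, and its kernel in degree zero is $G$. Moreover, for $m\geq1$, a character $\chi$ kills $U_P^m$ if and only if $\Sw_P(\chi)<m$. We use the same notation with primes for $\Gamma'$.

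By (1), the identification of the duals restricts to isomorphisms $\iota_P:U^1_P\lra U^1_{P'}$ with
\begin{equation}\label{eq:isometry}
v_{P'}(\iota_P(u)-1)=v_P(u-1).
\end{equation}
Let $\iota:U\lra U'$ be their product, and put $K_1:=K^\times\cap U$. For $a\in K_1$, the pair $(\dv_\Gamma a,a)$ has trivial class. So the class $c(a)$ of $(\varphi(\dv_\Gamma a),\iota(a))$ lies in $G'$. This defines a homomorphism $c:K_1\lra G'$. If $c(a)=0$, then
\begin{equation}\label{eq:global}
\iota(a)\in K'\subseteq K'_{S'},\qquad \dv\,\iota(a)=\varphi(\dv\,a).
\end{equation}
Conversely, $\iota(a)\in K'$ implies $c(a)=0$. To see this, apply \eqref{eq:global} to $a^h$, where $h:=\#G'$.

Let $R\subseteq K'_{S'}$ be the $K'$-span of $\iota(K_1)$. It is a $K'$-algebra of dimension at most $h$. Choose a $K'$-linear map $\rho:R\lra R$ with kernel $K'$, and put $\kappa(a):=\rho(\iota(a))/\iota(a)$. Then $\kappa(a)$ depends only on $c(a)$, and it is zero if and only if $c(a)=0$.

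\smallskip\noindent
(3) \emph{Construction of additive maps.}
Let $L\subseteq O$ be a finite $\F_p$-subspace containing $1$. We construct an additive map $\gamma_L:L\lra K'$ such that
\begin{equation}\label{eq:gamma}
\gamma_L(1)=1,\qquad \dv\,\gamma_L(u)=\varphi(\dv\,u)\quad(0\neq u\in L).
\end{equation}
Choose $z\in O$ with a pole at every point of $S$. Let $\delta$ be the degree of its divisor of poles, and put $r:=h\delta+1$. Choose a finite subspace $W\subseteq O$ of dimension greater than $rh\cdot\#L$. Let $V$ be the span of the products $wu$ $(w\in W,\ u\in L)$, and put
\[
a:=z^n\prod_{0\neq v\in V}v,
\]
where $n$ is large. In what follows, $O(1)$ denotes a quantity bounded independently of $n$. We have $\deg\dv_\Gamma a=n\delta+O(1)$, and $v_P(v/a)=-nv_P(z)+O(1)$ for $P\in S$ and $0\neq v\in V$. So we can define
\[
\Theta:V\lra R,\qquad \Theta(v):=\iota(1+v/a).
\]

We show that every $r$-fold difference of $\Theta$ is zero for large $n$. Choose representatives $a_j\in K_1$ for the values of $c$. By \eqref{eq:global}, each $\Theta(v)$ is the product of some $\iota(a_j)$ and an element of $K'$ whose poles are bounded by $\varphi(\dv_\Gamma a)$ plus a fixed divisor. Fix $P'\in S'$. The image $K''$ of $R$ in $K'_{P'}$ is an extension field of $K'$ of degree at most $h$. The image in $K''$ of an $r$-fold difference of $\Theta$ has a divisor of poles of degree at most $hn\delta+O(1)$. By Lemma \ref{lem:diff}, it vanishes to order at least $rn+O(1)$ at the place given by $K''\subseteq K'_{P'}$. Since $r>h\delta$, it is zero.

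Choose an open additive subgroup $\mathfrak o\subseteq K'_{S'}$ which contains no nonzero value of $\kappa$. For large $n$ the elements $\Theta(v)$ are close to $1$, so
\[
\kappa(1+v/a)\equiv\rho(\Theta(v))\pmod{\mathfrak o}.
\]
Hence the map $v\mapsto\kappa(1+v/a)\bmod\mathfrak o$ has vanishing $r$-fold differences. Its values span an $\F_p$-space of dimension at most $h$. So it is given by at most $h$ polynomials on $V$ of degree less than $r$. Consider the equations in $w\in W$
\[
\kappa(1+wu/a)\equiv0\pmod{\mathfrak o}\qquad(u\in L).
\]
They have the solution $w=0$, and the sum of their degrees is less than $\dim W$. By the Chevalley-Warning theorem they have a solution $w\neq0$. Put $b:=a/w$. Then $b/u\in O$ for $0\neq u\in L$, and $c(1+u/b)=0$ for all $u\in L$. So
\[
\beta(u):=\iota(1+u/b)-1
\]
belongs to $K'$.

Let $0\neq u\in L$. By \eqref{eq:global}, the poles of $\beta(u)$ on $\Gamma'$ are bounded by the effective divisor $\varphi(\dv_\Gamma(b/u))$. By \eqref{eq:isometry}, $v_{P'}(\beta(u))=v_P(u/b)$ for $P\in S$. Thus $\dv\,\beta(u)\geq\varphi(\dv(u/b))$, and equality holds because both sides have degree zero.

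For $u,u'\in L$, the function $\beta(u+u')-\beta(u)-\beta(u')$ has poles of total degree at most $n\delta+O(1)$. By Lemma \ref{lem:diff} for second differences, its zeros on $S'$ have total degree at least $2n\delta+O(1)$. So it is zero for large $n$. Therefore $\gamma_L:=\beta/\beta(1)$ is additive and satisfies \eqref{eq:gamma}.

\smallskip\noindent
(4) \emph{Multiplicativity.}
Only finitely many functions have a given divisor. So, by a diagonal argument, there is an additive map $\gamma:O\lra O'$ satisfying \eqref{eq:gamma} on all of $O$. Fix $0\neq u\in O$. For $0\neq v\in O$, the function $\lambda(v):=\gamma(uv)/(\gamma(u)\gamma(v))$ is a constant. If $\dv\,v\neq\dv\,v'$, then $\gamma(v)$ and $\gamma(v')$ are linearly independent over the constant field of $K'$, and additivity gives $\lambda(v)=\lambda(v+v')=\lambda(v')$. It follows that $\lambda(v)=\lambda(1)=1$ for all $v$.

So $\gamma$ is an injective ring homomorphism. It defines a morphism $\nu$ between the complete curves with $\nu^*\dv\,u=\varphi(\dv\,u)$ for $0\neq u\in O$. Comparing the degrees of divisors of poles, we see that $\nu$ is an isomorphism. For $x\in|\Gamma|$, some positive multiple of $x$ is the divisor of zeros of an element of $O$, by the Riemann-Roch theorem and the finiteness of the class number. So $\nu^{-1}(x)=\varphi(x)$, and $\nu^{-1}$ restricts to the required isomorphism.
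\end{proof}

By Propositions \ref{prop:curves} and \ref{prop:dimone}, for each good curve $\Gamma$ there is a nonconstant morphism $u_\Gamma:\Gamma\lra Y$ such that
\begin{equation}\label{eq:ugamma}
u_\Gamma^*\chi=(\alpha\chi)|_\Gamma\qquad(\chi\in H(Y)).
\end{equation}
To glue these morphisms, we need to bound their degrees.

\begin{lem}\label{lem:degree}
Let $f$ be a rational function with $df\neq0$ on a smooth projective connected curve of genus $g$ over $\Fb$, and put $m:=p^2+1$. Then $\deg f\leq\sum_P\Sw_P[f^m]+4g$, where $P$ runs through the poles of $f$.
\end{lem}

\begin{proof}
Let $P$ be a pole of order $n_P$, and let $\delta_P\geq0$ be the order at $P$ of $df/f$ as a logarithmic form. Then $d(f^m)$ has logarithmic pole order $mn_P-\delta_P$. Locally we can write $f^m=f'+y^p-y$, where $f'$ has pole order $\Sw_P[f^m]$ and $y$ has pole order at most $mn_P/p$. So $mn_P-\delta_P\leq\max(\Sw_P[f^m],mn_P/2)$, which implies
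\[
mn_P\leq\Sw_P[f^m]+2\delta_P.
\]
The form $df/f$ has at most $2\deg f$ poles, all simple, so $\sum_P\delta_P\leq2g+2\deg f$. Summing over $P$ and using $m\geq5$, we obtain the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The uniqueness follows from Lemmas \ref{lem:unique} and \ref{lem:phi}. For the existence, it suffices to construct a morphism $u:X\lra Y$ with $u^*=\alpha$. Indeed, by symmetry we then have $u':Y\lra X$ with $u'^*=\alpha^{-1}$. By Lemmas \ref{lem:interp} and \ref{lem:unique}, both composites are powers of $\Fr$ on the perfections, so $u_{\perf}$ is an isomorphism.

First we spread out a component of the normalized geometric generic fibre of $X\lra\Af^{d-1}$. We obtain an integral affine scheme $S$, a dominant quasi-finite map $S\lra S_0$, and a smooth projective family of geometrically connected curves $\ol{\cC}\lra S$. We also obtain a nonempty union $\partial\subseteq\ol{\cC}$ of disjoint sections and a dominant quasi-finite morphism
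\[
\nu:\cC:=\ol{\cC}\setminus\partial\lra X
\]
over $\Af^{d-1}$. For $t\in|S|$, the map $\cC_t\lra X$ factors through a good curve. So \eqref{eq:ugamma} gives a nonconstant morphism $u_t:\cC_t\lra Y$ with $u_t^*\chi=(\nu^*\alpha\chi)|_{\cC_t}$ for all $\chi$.

After extracting $p$-th roots of all the coordinates as often as possible, we may assume that $d(u_t^*g_j)\neq0$ for some $j$. Then, for each $i$, one of $u_t^*g_i$ and $u_t^*(g_i+g_j)$ has nonzero differential. The finitely many characters $\nu^*\alpha[g_i^m]$ and $\nu^*\alpha[(g_i+g_j)^m]$, where $m=p^2+1$, are defined by functions on $\cC$. So their Swan conductors on $\cC_t$ are bounded independently of $t$. By Lemma \ref{lem:degree}, there is an $M$ such that $u_t^*g_i\in H^0(\ol{\cC}_t,\cO(M\partial_t))$ for all $i$ and $t$.

The morphisms from fibres of $\cC$ to $Y$ which satisfy this bound are parametrized by an $S$-scheme of finite type, and $u_t$ is a $k(t)$-point of it. The closure of these points has an irreducible component which dominates $S$. Let $Z$ be a nonempty smooth affine open subset of that component. We have the universal morphism $U:\cC_Z\lra Y$, and we write $\nu$ also for the map $\cC_Z\lra X$.

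For $\chi\in H(Y)$, the character $U^*\chi-\nu^*\alpha\chi$ is trivial on the fibres over a dense set of closed points of $Z$. The number of geometric components of the fibres of the associated covering is a constructible function. So this character is trivial on the geometric generic fibre. It therefore comes from $H(Z)$, by the homotopy exact sequence for a smooth surjection with geometrically connected generic fibre over a normal base \cite[Lem.~2]{KL81}.

For $w\in|\cC_Z|$, put $\zeta(w):=U_*w-\varphi(\nu_*w)\in Z_0(Y)$. By the previous paragraph and Lemma \ref{lem:interp},
\[
\deg(w')\,\zeta(w)=\deg(w)\,\zeta(w')
\]
whenever $w,w'$ lie in the same fibre over $Z$. The cycle $\zeta(w)$ has degree zero, so if it is nonzero, then its support contains $\varphi(\nu(w))$. This point takes infinitely many values as $w$ runs through a fibre. Hence $\zeta(w)=0$ for all $w$. In particular, $U$ induces $\varphi\circ\nu$ on closed points.

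Next we descend $U$. Replace $Z$ by an integral closed subscheme which is dominant and generically finite over $S$. Take a finite normal extension $\Omega$ of the function field $K(X)$ which contains $K(\cC_Z)$, and put $G:={\rm Aut}(\Omega/K(X))$. Then $U$ is defined on a nonempty $G$-stable affine open subset of the normalization of $X$ in $\Omega$. For $\sigma\in G$, the morphisms $U\sigma$ and $U$ agree on closed points. So $\Fr^aU\sigma=\Fr^bU$ for some $a,b$, by Lemma \ref{lem:unique}. Since $\sigma$ has finite order and $U$ is nonconstant, we have $a=b$, and so $U\sigma=U$. The field $\Omega^G$ is purely inseparable over $K(X)$. Hence, after composition with a power of $\Fr$, the map $U$ descends to a morphism $u:X^\circ\lra Y$ on a dense affine open subset of $X$ which induces $\varphi$ on $|X^\circ|$. As $\varphi$ preserves degrees, $u^*\chi=(\alpha\chi)|_{X^\circ}$ for all $\chi$.

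Finally we extend $u$ to $X$. Suppose that $u^*b$ has a pole along a prime divisor of $X$, for some $b\in B$. Write $u^*b=f^{p^k}$ with $f\in K(X)$ and $df\neq0$, and let $n>0$ be the order of the pole of $f$. For every $m$ prime to $p$, the character $[f^m]=\alpha[b^m]$ is defined on all of $X$. So $f^m=a+y^p-y$ with $a\in A$ and $y\in K(X)$, and $y$ has pole order $mn/p$. In the equation
\[
mf^{m-1}df=da-dy,
\]
the left hand side has pole order $mn+O(1)$, while the right hand side has pole order at most $mn/p+1$. This is impossible for large $m$. Since $X$ is normal, $u$ extends to $X$. By the Chebotarev density theorem, $u^*=\alpha$.
\end{proof}

It remains to prove the corollary. The first half of the argument adapts that of Tamagawa \cite{T97}.

\begin{proof}[Proof of Corollary \ref{cor:anab}]
The injectivity follows from the uniqueness in Theorem \ref{thm:main}. For the surjectivity, let $\theta:\pi_1(X)\lra\pi_1(Y)$ be an isomorphism which commutes with $\deg$. Let $\wt X$ be the universal covering of $X$. For an open subgroup $\Pi\subseteq\pi_1(X)$, let $X_\Pi$ be the corresponding covering, which is again a smooth affine variety. We call $\gamma\in\pi_1(X)$ a \emph{Frobenius power} if it is a positive power of the Frobenius element of a closed point of $\wt X$.

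Let $\gamma$ be an element whose degree is a positive integer $n$. Then $\gamma$ is a Frobenius power if and only if $X_\Pi(\F_{p^n})\neq\emptyset$ for all open subgroups $\Pi$ containing $\gamma$. The necessity is clear. Conversely, the inverse limit of these nonempty finite sets is nonempty. An element of it gives a Frobenius power of degree $n$ in the closed subgroup generated by $\gamma$. Since $\deg$ is injective on this subgroup, that Frobenius power is $\gamma$.

By the trace formula and Poincar\'e duality, $\#X_\Pi(\F_{p^n})$ is a positive multiple of the alternating sum of the traces of the $n$-th power of arithmetic Frobenius on the $\ell$-adic cohomology of a geometric component of $X_\Pi$. Achinger \cite[Thm.~1.1.1]{A17} proved that every connected affine $\F_p$-scheme is a $K(\pi,1)$. That is, its etale cohomology with finite locally constant coefficients is the cohomology of its fundamental group. So $X_\Pi(\F_{p^n})\neq\emptyset$ if and only if
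\[
\sum_i(-1)^i\,\Tr\bigl(\gamma\mid H^i(\Pi\cap\ker(\deg),\Q_\ell)\bigr)\neq0,
\]
where $\gamma$ acts by conjugation. It follows that $\theta$ and $\theta^{-1}$ preserve Frobenius powers.

For each $\Pi$, the map $\theta$ induces an isomorphism $\alpha_\Pi:H(Y_{\theta(\Pi)})\lra H(X_\Pi)$. By Lemma \ref{lem:interp}, the groups of zero-cycles embed into the duals of these groups. By what we have shown, the dual of $\alpha_\Pi$ matches the positive multiples of closed points on the two sides and preserves their degrees. So it matches the closed points themselves, and $\alpha_\Pi$ preserves $L$-functions. By Theorem \ref{thm:main}, $\alpha_\Pi$ is induced by an isomorphism
\[
u_\Pi:(X_\Pi)_{\perf}\lra(Y_{\theta(\Pi)})_{\perf}.
\]

Let $u$ be such an isomorphism for $\Pi=\pi_1(X)$. By Lemmas \ref{lem:interp} and \ref{lem:unique}, two morphisms which induce the same map on characters differ by a power of $\Fr$. So we can normalize each $u_\Pi$ uniquely so that it lies over $u$. For the same reason the $u_\Pi$ are then compatible with each other, and $u_\Pi\circ\gamma=\theta(\gamma)\circ u_\Pi$ for normal $\Pi$ and $\gamma\in\pi_1(X)$. Their limit is a lift of $u$ to the universal coverings which induces $\theta$.
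\end{proof}

\appendix

\section{An inequality for Euler characteristics}

In this appendix we work over $\Fb$. Let $\Lambda$ be a finite field of characteristic $\ell\neq p$, and let $\ol C$ be a smooth projective connected curve of genus $g\geq2$. We prove the following inequality, which was used in \eqref{eq:bound}.

\begin{prop}\label{prop:euler}
Let $W$ be a smooth affine scheme of pure dimension $d\geq1$, let $f:W\lra\ol C^{\,d}$ be a quasi-finite morphism, and let $\cL$ be a locally constant sheaf of finite dimensional $\Lambda$-vector spaces on $W$. For a closed point $c\in\ol C^{\,d-1}$, put $W_1:=f^{-1}(\{c\}\times\ol C)$. Then
\[
-e(W_1,\cL)\leq(-1)^de(W,\cL).
\]
\end{prop}

We deduce it from a positivity property of perverse sheaves. The inductive method is modelled on the proof of the analogous positivity on a torus (see \cite{GL96}).

\begin{lem}\label{lem:positive}
Let $\cP$ be a perverse sheaf of $\Lambda$-modules on $\ol C^{\,n}$. Then $e(\cP)\geq0$. If $n\geq1$ and $i_c:\{c\}\times\ol C^{\,n-1}\lra\ol C^{\,n}$ is the inclusion of a closed fibre of the first projection, then $e(i_c^*\cP[-1])\leq e(\cP)$.
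\end{lem}

\begin{proof}
We use induction on $n$, the case $n=0$ being clear. Let $\pi$ be the first projection. For a closed point $c\in\ol C$, let $\Psi_c$ and $\Phi_c$ be the complexes of nearby and vanishing cycles of $\cP[-1]$ with respect to $\pi$. By Gabber's theorem \cite[Cor.~4.5, 4.6]{I94}, they are perverse sheaves on $\ol C^{\,n-1}$. So their Euler characteristics are nonnegative. Moreover,
\[
e(i_c^*\cP[-1])=e(\Psi_c)-e(\Phi_c).
\]
By proper base change, $R\Gamma(\Psi_c)$ is the geometric generic stalk of $R\pi_*\cP[-1]$, with its action of the inertia group at $c$. Hence $r:=e(\Psi_c)$ is independent of $c$. The Grothendieck-Ogg-Shafarevich formula for $R\pi_*\cP$ reads
\begin{equation}\label{eq:gosP}
e(\cP)=(2g-2)r+\sum_c\bigl(e(\Phi_c)+\Sw_cR\Gamma(\Psi_c)\bigr).
\end{equation}

The wild inertia group at $c$ acts on $\Psi_c$ through a finite $p$-group. So $\Psi_c$ is the direct sum of its isotypic components. They are perverse, so their Euler characteristics are nonnegative by the induction hypothesis. Thus every irreducible representation of the wild inertia group has nonnegative multiplicity in the virtual representation $R\Gamma(\Psi_c)$. This implies $\Sw_cR\Gamma(\Psi_c)\geq0$.

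Now \eqref{eq:gosP} gives $e(\cP)\geq r\geq0$. Since $e(i_c^*\cP[-1])\leq r$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:euler}]
Write $c=(c_1,\dots,c_{d-1})$. For $1\leq j\leq d$, let $f_j:W_j\lra\ol C^{\,j}$ be the restriction of $f$ over $\{(c_1,\dots,c_{d-j})\}\times\ol C^{\,j}$, and put $\cP_j:=f_{j!}(\cL|_{W_j})[j]$. By base change, $\cP_{j-1}=i^*\cP_j[-1]$, where $i$ is the inclusion of a fibre of the first projection.

We show by descending induction that each $\cP_j$ is perverse. For $j=d$ this holds because $f$ is affine and quasi-finite \cite[Cor.~4.1.3]{BBD82}. Suppose that $\cP_j$ is perverse. The complement of the fibre is an affine open immersion, so $\cP_{j-1}$ lies in perverse degrees $\geq0$ by \cite[Cor.~4.1.10]{BBD82}. It also lies in perverse degrees $\leq0$, because it is a sheaf placed in degree $-(j-1)$ on a scheme of dimension $j-1$.

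By Lemma \ref{lem:positive}, we obtain $e(\cP_1)\leq e(\cP_2)\leq\dots\leq e(\cP_d)$. This is the required inequality.
\end{proof}

\end{document}
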